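# A Langlands classification for quantum affine symmetric pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a quantum symmetric pair subalgebra of an untwisted quantum loop algebra $U$, of arbitrary Satake type. We prove that $M\otimes V$ is generically irreducible for all simple finite-dimensional modules $M$ over $B$ and $V$ over $U$. This answers a question of Appel and Vlaar, and shows that their tensor K-matrix is always rational up to a scalar.

We then prove a Langlands classification. Every simple finite-dimensional weight $B$-module is the head of $T\otimes L$ for a unique tempered $B$-module $T$ and a unique simple $U$-module $L$ with spectral parameters in a fixed half of the spectrum. The tempered modules are in turn classified in terms of discrete ones. We also obtain boundary analogues of the Kang–Kashiwara–Kim–Oh theorem on simple heads and of the Akasaka–Kashiwara irreducibility criterion.

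## 1. Introduction

Simple finite-dimensional modules over a quantum loop algebra $U$ are classified by Drinfeld polynomials. Each is the head of an ordered tensor product of fundamental modules. We develop the corresponding theory for quantum symmetric pair subalgebras $B\subset U$ [Ko]. Highest weight arguments are not available here: in general $B$ has no triangular decomposition, and its natural torus can be trivial.

### 1.1. Previous results

Appel and Vlaar proved that a simple $U$-module $V$ is generically irreducible over $B$ [AV1]. An analogue for category $\mathcal O$ and the Drinfeld coproduct was recently proved in [ALPV].

In [AV2] they constructed a formal tensor K-matrix on $M\otimes V$ for every weight $B$-module $M$. They proved that it is rational up to a scalar when $M$ is the restriction of a simple $U$-module. Generic irreducibility of $M\otimes V$, and rationality for other $M$, were left open [AV2, §1.5, §6.5].

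Simple $B$-modules have been classified in special cases, notably in rank one by Ito and Terwilliger [IT] and for symplectic twisted $q$-Yangians by Gow and Molev [GM]. Schlösser classified the one-dimensional modules in all types [S]. For twisted Yangians of various classical types there are classifications [Mo, MR, GRW] and sufficient conditions for irreducibility [Mu]. We know of no earlier classification theorem that applies to all affine Satake diagrams beyond dimension one.

### 1.2. Results

Let $\mathcal C$ be the category of finite-dimensional type 1 $U$-modules. Let $\mathcal M$ be the category of finite-dimensional weight $B$-modules, called $\mathcal C_\theta$ in [AV2]. For split pairs $\mathcal M$ contains all finite-dimensional modules. In general it contains every simple one up to a twist [AV2, Prop. 5.2.3].

For $V\in\mathcal C$, let $V_a$ be its spectral shift, $DV$ its dual, and $\overline V$ its reflection, that is, the twisted module which is the target of the K-matrix. Precise definitions are in §2.

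**Theorem A.** *Let $M\in\mathcal M$ and $V\in\mathcal C$ be simple. Then $M\otimes V_a$ is simple for all but finitely many $a$. The tensor K-matrix $M\otimes V_z\to M\otimes\overline{V_z}$ is a scalar multiple of a rational intertwiner, which is unique up to a scalar.*

Dividing out scalars in [AV2, Thm. 6.4.2] now gives rational solutions of the reflection equation for every simple $M$.

Let $\mathcal F$ be the set of isomorphism classes of fundamental $U$-modules. The simple objects of $\mathcal C$ are the modules $L(m)$, where $m$ is a finite multiset in $\mathcal F$, or equivalently a tuple of Drinfeld polynomials. We fix an *exponent* $e:\mathcal F\to\mathbb R$, which is a logarithm of the spectral parameter and satisfies
$$e(DV)=e(V)+h\quad(h>0),\qquad e(\overline V)=-e(V).$$

Let $\mathcal F_0$ be the finite set of $V\in\mathcal F$ with $\overline V\cong V$. Let $\mathcal F_+$ consist of all $V$ with $e(V)>0$, together with one member of each pair $V\not\cong\overline V$ of exponent $0$. Put $\mathcal P=\mathcal F_0\sqcup\mathcal F_+$. Fix a total order on $\mathcal P$ in which $e$ is weakly increasing and $\mathcal F_0$ comes first.

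Call a simple $M\in\mathcal M$

* *tempered* if $M\otimes DV$ is simple for all $V\in\mathcal F_+$;
* *discrete* if $M\otimes DV$ is simple for all $V\in\mathcal P$.

By Theorem 4.3 below, these conditions say that the singularities of the K-matrices of $M$ lie in the strip $|e|\le h$, with prescribed behaviour on its boundary.

**Theorem B (Langlands classification).** *Let $T$ be tempered and let $m=\{V_1\le\dots\le V_n\}$ be a multiset in $\mathcal F_+$.*

1. *The modules $T\otimes V_1\otimes\dots\otimes V_n$ and $T\otimes L(m)$ have the same simple head $J(T,m)$. It occurs once as a composition factor, and it is the image of the renormalized K-matrix $T\otimes L(m)\to T\otimes\overline{L(m)}$.*
2. *Every simple object of $\mathcal M$ is isomorphic to $J(T,m)$ for exactly one pair $(T,m)$.*
3. *The Grothendieck group $K_0(\mathcal M)$ is a free module over the polynomial ring $\mathbb Z[\mathcal F_+]\subset K_0(\mathcal C)$, with the tempered modules as a basis.*

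A *chain* ending at $N$ consists of simple modules $M_0,\dots,M_n=N$, taken up to isomorphism, and elements $V_1\le\dots\le V_n$ of $\mathcal P$, such that $M_0$ is discrete and $M_k$ is a quotient of $M_{k-1}\otimes V_k$.

For $V\in\mathcal F_0$ put $\ell_V(M)=\infty$ if $M\otimes V$ is simple. Otherwise put $\ell_V(M)=\mathfrak d(M,V)/2$, where $\mathfrak d(M,V)$ is the order of the pole of the inverse K-matrix (§4).

**Theorem C.** *Every simple $N\in\mathcal M$ is the end of exactly one chain. It is tempered if and only if all $V_k$ in this chain lie in $\mathcal F_0$.*

*Let $M$ be discrete and let $m$ be a finite multiset in $\mathcal P$, with multiplicities $m(V)$. The number of simple modules whose chain has $M_0=M$ and $\{V_1,\dots,V_n\}=m$ is*
$$2^{\,\#\{V\in\mathcal F_0\ :\ m(V)>\ell_V(M)\}}.$$

Thus a simple $B$-module is specified by a discrete module, a tuple of Drinfeld polynomials modulo reflection of their roots, and an explicit finite set of signs. As in Langlands' theorem for reductive groups, the discrete modules are the input of the classification. We do not list them.

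Call a simple $V\in\mathcal C$ *real* if $V\otimes V$ is simple, and *admissible* if moreover $V\otimes\overline{DV}$ is simple. All but finitely many spectral shifts of a real module are admissible. Theorem 4.3 shows that $M\otimes V$ has a simple head whenever $M$ is simple and $V$ is admissible.

**Theorem D.** *Let $M\in\mathcal M$ be simple, and let each of $V_1,\dots,V_n$ be fundamental or admissible. Then $M\otimes V_1\otimes\dots\otimes V_n$ is simple if and only if all the modules*
$$M\otimes V_k,\qquad V_k\otimes V_l,\qquad \overline{V_k}\otimes V_l\qquad(k\ne l)$$
*are simple.*

### 1.3. Sources of the method

The degeneration of $B$ to a nilpotent subalgebra comes from [AV1]. The new point in Theorem A is that a partial trace of the first-order term recovers the action on $M$.

Renormalized intertwiners were used to find simple heads in [KKKO]. The invariants $\mathfrak d(\,\cdot\,,DV)$ are modelled on [KKOP, KP]. Theorem D is modelled on the conjecture of [AK], proved in [FM, Ka]. The signs in Theorem C play the role of Knapp–Stein R-groups.

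## 2. Preliminaries

### 2.1. Quantum loop algebras

The ground field is $\mathbb F=\overline{\mathbb C(q)}$. The algebra $U=U_q(L\mathfrak g)$ has generators $E_i,F_i,K_i^{\pm1}$, indexed by the affine Dynkin diagram $I$, with
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i .$$
The module $V_a$ is the pullback of $V$ under $E_0\mapsto aE_0$, $F_0\mapsto a^{-1}F_0$. The dual $DV$ comes with maps $\mathrm{ev}:DV\otimes V\to\mathbf 1$ and $\mathrm{coev}:\mathbf 1\to V\otimes DV$. The other dual is $D^{-1}V$. The ring $K_0(\mathcal C)$ is the commutative polynomial ring on $\mathcal F$ [FR].

Let $z$ be an indeterminate and put $u=z-1$. A matrix over $\mathbb F(z)$ is *primitive* if it is regular and nonzero at $z=1$.

For simple $W,A\in\mathcal C$, the intertwiners $W\otimes A_z\to A_z\otimes W$ form a line, spanned by an isomorphism [KS, C]. Let $R$ be a primitive one. Put $\mathbf r_{W,A}=R(1)$, and let $\mathfrak d(W,A)$ be the order of the pole of $R^{-1}$ at $z=1$. This number is symmetric in $W$ and $A$, and it vanishes if $W\otimes A$ is simple.

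Write $V_{i,a}$ for the fundamental module with highest monomial $Y_{i,a}$. Then $DV_{i,a}=V_{i^*,aq^{\pm h}}$. Here $h$ is the lacing number times the dual Coxeter number, and the sign depends only on conventions. Choose a homomorphism $\nu:\mathbb F^\times\to\mathbb R$ with $\nu(q^{\pm1})=1$ for this sign. Put $e(V_{i,a})=\nu(a)+e_0$, where the constant $e_0$ is fixed in Lemma 2.1. We use the following known facts.

**(C1)** [C, Ka] Let $m=\{V_1,\dots,V_n\}$ with $e(V_1)\le\dots\le e(V_n)$. Then $V_1\otimes\dots\otimes V_n$ has simple head $L(m)$, of multiplicity one, and $L(m)$ embeds in $V_n\otimes\dots\otimes V_1$.

**(C2)** [FM, §6; Ka] A tensor product of fundamental modules is simple if and only if all the pairwise products are. If $V,W\in\mathcal F$ and $V\otimes W$ is reducible, then their spectral parameters have ratio in $q^{\mathbb Z}$, and $0<|e(V)-e(W)|\le h$. The value $h$ occurs only for $W=D^{\pm1}V$.

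**(C3)** Let $V_1,\dots,V_n\in\mathcal F$ and let $L(m)$ be a composition factor of $V_1\otimes\dots\otimes V_n$. Every member of $m$ is one of the $V_k$ or has exponent greater than $\min e(V_k)$. If $n=2$, $V_2\ne D^{\pm1}V_1$ and $m\neq\{V_1,V_2\}$, then $m$ is nonempty and all its members have exponent greater than $\min e(V_k)$.

**(C4)** $\mathfrak d(V,DV)=1$ for $V\in\mathcal F$. The set $Z_{ij}=\{\nu(b/a): V_{i,a}\otimes V_{j,b}\text{ is reducible}\}$ is finite, nonempty and symmetric about $0$. Both facts follow from the known denominator formulas; see [FO, KKOP].

**(C5)** [AV1, §6] A simple $V\in\mathcal C$ remains simple over the subalgebra generated by the $E_i$. By the Chevalley involution $\omega$, the same holds for the $F_i$.

Fact (C3) is a standard consequence of [FM, §6]. The $q$-character of $V_{i,a}$ is the sum of $Y_{i,a}$, of $Y_{i^*,aq^h}^{-1}$, and of monomials in the $Y_{j,aq^k}^{\pm1}$ with $0<k<h$. In each of the latter, the variables with smallest $k$ have positive powers and those with largest $k$ have negative powers. So a dominant monomial in a product of such characters involves only the highest monomials of the factors and variables lying strictly between them. For two factors $V_{i,a}$ and $V_{j,aq^k}$ with $k>0$, a non-highest dominant monomial has the form $m'Y_{j,aq^k}$, where $m'$ is a monomial of $V_{i,a}$ ending in $Y_{j,aq^k}^{-1}$. This gives (C3) for either sign of $\nu(q)$.

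If $V$ is real, then $\mathrm{Hom}(DV\otimes V,V\otimes DV)\cong\mathrm{End}(V\otimes V)$ is one-dimensional. We may therefore take
$$\mathbf r_{DV,V}=\mathrm{coev}\circ\mathrm{ev}.\tag{2.1}$$
If two regular matrices have product $u\cdot\mathrm{id}$, then at $z=1$ the kernel of each is the image of the other, by Smith normal form. Hence (C4) gives
$$\ker\mathbf r_{V,DV}=\mathrm{coev}(\mathbf 1)\qquad(V\in\mathcal F).\tag{2.2}$$

### 2.2. The coideal subalgebra and its K-matrix

Let $B\subset U$ be the right coideal subalgebra attached to a generalized Satake diagram $(I_\bullet,\tau)$, with parameters as in [AV2]. It is generated by the $E_j$ with $j\in I_\bullet$, certain grouplike elements $K_\mu$, and elements
$$B_i=F_i+y_iK_i^{-1}+\sigma_iK_i^{-1}\qquad(i\in I).$$
Here $\sigma_i\in\mathbb F$, and $y_i$ is a polynomial without constant term in the $E_j$, $j\in I$. Both vanish for $i\in I_\bullet$. Consequently
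$$\Delta B_i=B_i\otimes K_i^{-1}+1\otimes F_i+Z_i,\tag{2.3}$$
where $Z_i\in B\otimes U$ has second leg of positive principal degree.

The category $\mathcal M$ is closed under subquotients and under $X\mapsto X\otimes V$ for $V\in\mathcal C$. We will repeatedly use the adjunction
$$\mathrm{Hom}_B(X\otimes V,Y)\cong\mathrm{Hom}_B(X,Y\otimes DV).$$

The twist automorphism in [AV2, §6.4] differs from $\omega\tau$ by conjugation with operators acting on $\mathcal C$ and by a rescaling of the $E_i,F_i$. So the twisted module is isomorphic to
$$\overline V:=\big((\omega\tau)^*V\big)_c$$
for a constant $c\in\mathbb F^\times$ independent of $V$. Since $\omega\tau$ is an involution reversing the coproduct, we have
$$\overline{\overline V}\cong V,\qquad \overline{V_a}\cong\overline V_{1/a},\qquad \overline{V\otimes W}\cong\overline W\otimes\overline V,\qquad \overline{DV}\cong D^{-1}\overline V .$$

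We use the following part of [AV2, Thms. 5.6.1 and 6.4.2]. The square root appears because the grading used there may correspond to $z^2$ in ours.

**(K)** For $X\in\mathcal M$ and simple $A\in\mathcal C$ there is a $B$-linear isomorphism
$$\mathbb K_{X,A}:X\otimes A_z\to X\otimes\overline{A_z}$$
over $\mathbb F((z^{1/2}))$, natural in $X$. For $W\in\mathcal C$,
$$\mathbb K_{X\otimes W,A}=(1\otimes\mathcal R')(\mathbb K_{X,A}\otimes1)(1\otimes\mathcal R),$$
where $\mathcal R:W\otimes A_z\to A_z\otimes W$ and $\mathcal R':\overline{A_z}\otimes W\to W\otimes\overline{A_z}$ are $U$-linear isomorphisms.

**Lemma 2.1.** *The operation $V\mapsto\overline V$ permutes $\mathcal F$ with finitely many fixed points. For a suitable $e_0$ we have $e(\overline V)=-e(V)$ for all $V\in\mathcal F$.*

*Proof.* The map $\omega\tau$ acts on weights by an automorphism of the finite root system. It therefore permutes the Weyl orbits of the fundamental weights. Thus $\overline{V_{i,a}}=V_{i',c_i/a}$ for a permutation $i\mapsto i'$ and constants $c_i$.

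Reflection preserves reducibility, so $Z_{j'i'}=Z_{ij}+\nu(c_i/c_j)$. By (C4), $\nu(c_i)$ is independent of $i$. Take $e_0=-\nu(c_i)/2$. ∎

By (C2) and Lemma 2.1, for $V,W\in\mathcal P$:
$$\begin{aligned}&V\otimes DW\text{ is simple if }V<W;\\ &\overline V\otimes DW\text{ and }V\otimes\overline{DW}\text{ are simple unless }V=W\in\mathcal F_0.\end{aligned}\tag{2.4}$$
In particular, every $V\in\mathcal F_+$ is admissible, and so are its tensor powers. Note also that $DV\in\mathcal F_+$ for all $V\in\mathcal P$.

## 3. Proof of Theorem A

Pull $V$ back along $E_i\mapsto tE_i$, $F_i\mapsto t^{-1}F_i$ for all $i\in I$. The result is isomorphic to $V_{t^s}$, where $s$ is the height of the null root. Let $\rho$ be the resulting action of $B$ on $M\otimes V$. By (2.3),
$$t\rho(B_i)=1\otimes F_i+t\,B_i\otimes K_i^{-1}+O(t^2).\tag{3.1}$$
Also $\rho(E_j)=E_j\otimes1+O(t)$ and $\rho(K_\mu)=K_\mu\otimes K_\mu$.

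Let $\mathcal A$ be the intersection of $\mathrm{End}(M\otimes V)[[t]]$ with the $\mathbb F((t))$-span of $\rho(B)$. It is a $t$-adically complete algebra. It is also *saturated*: if $x$ is a power series and $tx\in\mathcal A$, then $x\in\mathcal A$.

By (3.1), (C5) and Burnside's theorem, $\mathcal A/t\mathcal A$ contains $1\otimes\mathrm{End}V$. Lift the matrix units $1\otimes e_{ab}$ to a system of matrix units $\tilde e_{ab}\in\mathcal A$, and put
$$g=\sum_a(1\otimes e_{a1})\tilde e_{1a}=1+t\varphi+O(t^2).$$
Then $g\tilde e_{ab}g^{-1}=1\otimes e_{ab}$. Hence $g\mathcal Ag^{-1}=C\otimes\mathrm{End}V$ for a saturated subalgebra $C\subset\mathrm{End}(M)[[t]]$.

The partial trace $\mathrm{tr}_V$ maps $C\otimes\mathrm{End}V$ into $C$. We apply it to
$$g\,t\rho(B_i)\,g^{-1}=1\otimes F_i+t\big(B_i\otimes K_i^{-1}+[\varphi,1\otimes F_i]\big)+O(t^2).$$
The operator $F_i$ is nilpotent, and $\mathrm{tr}_V$ kills commutators with $1\otimes F_i$. Therefore $C$ contains an element
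$$t\,\mathrm{tr}_V(K_i^{-1})\,B_i+O(t^2).$$
The scalar $\mathrm{tr}_V(K_i^{-1})$ is a nonempty sum of powers of $q$, so it is nonzero. By saturation, $C/tC$ contains the operator $B_i$ on $M$. It contains $E_j$ and $K_\mu$ as well, by reduction modulo $t$.

Since $M$ is simple, $C/tC=\mathrm{End}M$. By Nakayama's lemma, $\rho(B)$ spans the full matrix algebra over $\mathbb F((t))$. This is the nonvanishing of a determinant which is a Laurent polynomial in $t$. Hence $M\otimes V_z$ is absolutely simple over $\mathbb F(z)$, and $M\otimes V_a$ is simple for all but finitely many $a$.

Finally, Hom spaces commute with extension of scalars. So (K) and Schur's lemma show that $\mathrm{Hom}_B(M\otimes V_z,M\otimes\overline{V_z})$ is one-dimensional over $\mathbb F(z)$, and that $\mathbb K_{M,V}$ is a multiple of its generator. ∎

The irreducibility argument did not use that $M$ is a weight module.

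## 4. Renormalized K-matrices and simple heads

Let $X\in\mathcal M$ be nonzero and $A\in\mathcal C$ simple. A *K-matrix for $(X,A)$* is a nonzero scalar multiple $\mathsf K$ of $\mathbb K_{X,A}$ which is rational in $z$ and regular at $z=1$. By naturality it induces a K-matrix on each nonzero subquotient of $X$.

If $W\in\mathcal C$ is simple, then (K) shows that
$$\mathsf K^W:=(1\otimes R')(\mathsf K\otimes1)(1\otimes R)$$
is a K-matrix for $(X\otimes W,A)$, where $R,R'$ are the primitive R-matrices. Its value at $z=1$ is
$$\mathsf K^W(1)=(1\otimes\mathbf r_{\overline A,W})(\mathsf K(1)\otimes1)(1\otimes\mathbf r_{W,A}).\tag{4.1}$$

For simple $M$, Theorem A gives a primitive K-matrix $\mathsf K_{M,A}$. Its value $\mathbf k_{M,A}:M\otimes A\to M\otimes\overline A$ at $z=1$ is the *renormalized K-matrix*. Let $\mathfrak d(M,A)$ be the order of the pole of $\mathsf K_{M,A}^{-1}$ at $z=1$.

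Thus $\mathfrak d(M,A)=0$ exactly when $\mathbf k_{M,A}$ is invertible. This holds whenever $M\otimes A$ is simple. Uniqueness in Theorem A gives $\mathfrak d(M,A)=\mathfrak d(M,\overline A)$. Specializing characters gives $[M\otimes A]=[M\otimes\overline A]$ in $K_0(\mathcal M)$.

**Lemma 4.1.** *Let $M,W,A$ be simple and let $S$ be a simple subquotient of $M\otimes W$. Then*
$$\mathfrak d(S,A)\le\mathfrak d(M,A)+\mathfrak d(W,A)+\mathfrak d(W,\overline A).$$
*The inequality is strict if $\mathsf K_{M,A}^W(1)$ induces zero on $S\otimes A$.*

*Proof.* The inverse of $\mathsf K_{M,A}^W$ has a pole of order at most the right-hand side. On $S$ this K-matrix induces $u^j\mathsf K_{S,A}$ times a unit, for some $j\ge0$. The inverse of that operator has a pole of order $j+\mathfrak d(S,A)$. ∎

Put $V^\dagger=\overline{DV}$. Then $\overline{V^\dagger}\cong DV$, $DV^\dagger\cong\overline V$ and $V^{\dagger\dagger}\cong V$. If $V$ is admissible, so is $V^\dagger$.

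**Lemma 4.2.** *Let $V$ be admissible. Let $X\in\mathcal M$ have simple head, with projection $p:X\to\mathrm{hd}X$. Suppose that some K-matrix $\mathsf K$ for $(X,V^\dagger)$ satisfies $(p\otimes1)\mathsf K(1)\ne0$. Then $X\otimes V$ has simple head.*

*Proof.* Let $\lambda$ be the composite
$$X\otimes V\otimes V^\dagger\xrightarrow{\ \mathbf r\ }X\otimes V^\dagger\otimes V\xrightarrow{\mathsf K(1)}X\otimes DV\otimes V\xrightarrow{\ \mathrm{ev}\ }X .$$
The first map is invertible, so $p\lambda\neq0$ by adjunction. By (2.1) and (4.1),
$$\mathsf K^V(1)=(1\otimes\mathrm{coev})\circ\lambda.\tag{4.2}$$

Let $Y\subsetneq X\otimes V$ be a submodule, and put $X'=\lambda(Y\otimes V^\dagger)$. By naturality, $\mathsf K^V(1)$ maps $Y\otimes V^\dagger$ into $Y\otimes DV$. Thus $X'\otimes\mathrm{coev}(\mathbf 1)\subset Y\otimes DV$, which means that $X'\otimes V\subset Y$.

So $X'\ne X$, and therefore $p(X')=0$. The nonzero map $p\lambda$ thus kills $Y\otimes V^\dagger$ for every proper submodule $Y$. It follows that the sum of all proper submodules is proper. ∎

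**Theorem 4.3.** *Let $M\in\mathcal M$ be simple and $V$ admissible.*

1. *$M\otimes V$ has a simple head $f_VM$. It is the image of $\mathbf k_{M,V}$ and the socle of $M\otimes\overline V$.*
2. *$M\otimes V$ is simple if and only if $\mathfrak d(M,V)=0$.*
3. *$f_V$ permutes the isomorphism classes of simple modules, with inverse $f_{V^\dagger}$.*

*Proof.* Lemma 4.2 applies to $X=M$ and $\mathsf K=\mathsf K_{M,V^\dagger}$. Its proof shows that the adjoint
$$\lambda^\sharp:M\otimes V\to M\otimes DV^\dagger\cong M\otimes\overline V$$
is nonzero and kills every proper submodule. So its image is the head.

The definition of $\lambda$ makes sense with $V_z$ in place of $V$, using the primitive R-matrix and $\mathsf K_{M,V^\dagger}(1/z)$. Hence $\lambda^\sharp$ is the value at $z=1$ of a regular intertwiner $M\otimes V_z\to M\otimes\overline{V_z}$. By Theorem A it is a nonzero multiple of $\mathbf k_{M,V}$. This proves (2) and all of (1) except the statement on the socle.

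The inclusion $f_VM\subset M\otimes DV^\dagger$ gives a nonzero map $f_VM\otimes V^\dagger\to M$. So $f_{V^\dagger}f_VM\cong M$, and (3) follows by symmetry.

For simple $N$, the space $\mathrm{Hom}(N,M\otimes\overline V)\cong\mathrm{Hom}(N\otimes V^\dagger,M)$ is then one-dimensional if $N\cong f_VM$ and zero otherwise. This identifies the socle. ∎

## 5. Self-reflected fundamental modules

Modules $V\in\mathcal F_0$ are not admissible and need a separate argument. For each of them fix an identification $\overline{V_z}\cong V_{1/z}$ which is regular and invertible at $z=1$.

Let $M$ be simple and $\mathsf K=\mathsf K_{M,V}$. By Theorem A, $\mathsf K(1/z)\mathsf K(z)$ is a scalar, and it vanishes to order $\mathfrak d(M,V)$ at $z=1$. So $k=\mathsf K(1)\in\mathrm{End}_B(M\otimes V)$ satisfies $k^2=0$ if $\mathfrak d(M,V)>0$. Otherwise we normalize $\mathsf K$ so that $k^2=1$.

If $W\otimes V$ is simple and $R(z):W\otimes V_z\to V_z\otimes W$ is primitive, we may take
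$$\mathsf K^W(z)=(1\otimes R(1/z)^{-1})(\mathsf K(z)\otimes1)(1\otimes R(z)).\tag{5.1}$$
Then $\mathsf K^W(1/z)\mathsf K^W(z)$ is the same scalar as $\mathsf K(1/z)\mathsf K(z)$.

**Proposition 5.1.** *Let $V\in\mathcal F_0$ and let $M$ be simple.*

1. *If $k$ is scalar, then $M\otimes V$ is simple. If $k^2=1$ and $k$ is not scalar, then $M\otimes V$ is the direct sum of two non-isomorphic simple modules. If $k^2=0$, then $M\otimes V$ is reducible, and its head and socle are simple and isomorphic to $\mathrm{im}\,k$.*

*Now let $T$ be a simple quotient of $M\otimes V$.*

2. *If $k^2=1$, then $\mathbf k_{T,V}$ is scalar. If $k^2=0$, then $\mathbf k_{T,V}$ is not scalar and $\mathfrak d(T,V)=\mathfrak d(M,V)-2$.*
3. *$M$ is determined up to isomorphism by $T$ and $V$.*
4. *$\ell_{V'}(T)=\ell_{V'}(M)$ for every $V'\in\mathcal F_0$ other than $V$.*

*Proof.* Since $V$ is real, the primitive intertwiner $V\otimes V_z\to V_z\otimes V$ can be written $R(z)=1+ur+O(u^2)$. Consider the linear map
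$$\mathrm{End}(V)^*\to\mathrm{End}V,\qquad \xi\mapsto(\mathrm{id}\otimes\xi)R(z).$$
Its transpose is the matrix of the intertwiner $DV_z\otimes V\to V\otimes DV_z$ obtained from $R(z)$ by duality. That intertwiner is primitive, so by (C4) its inverse has a simple pole.

At $z=1$ the map is $\xi\mapsto\xi(1)1$. By Smith normal form, its derivative induces an isomorphism from the kernel to the cokernel:
$$\{\xi:\xi(1)=0\}\xrightarrow{\ \sim\ }\mathrm{End}V/\mathbb F1,\qquad \xi\mapsto x_\xi:=(\mathrm{id}\otimes\xi)(r).\tag{5.2}$$

Write $\mathsf K=k+uk'+O(u^2)$. On $M\otimes V\otimes V$, formula (5.1) gives
$$\mathsf K^V=k_{12}+u\,(r_{23}k_{12}+k_{12}r_{23}+k'_{12})+O(u^2).\tag{5.3}$$
Each coefficient preserves $Y\otimes V$ for every submodule $Y\subset M\otimes V$. Apply functionals $\xi$ with $\xi(1)=0$ to the last leg and use (5.2). Writing $x$ for $1\otimes x$, we find that
$$Y\text{ is stable under }k\text{ and under }xk+kx\text{ for all }x\in\mathrm{End}V.\tag{5.4}$$
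If $Y\ne0$, the adjoint map $Y\otimes D^{-1}V\to M$ is onto. Equivalently,
$$\mathrm{End}(V)\,Y=M\otimes V.\tag{5.5}$$

(1) Suppose $k^2=1$. Put $p_\pm=(1\pm k)/2$ and $T_\pm=\mathrm{im}\,p_\pm$. On $T_\pm$ we have $xk+kx=\pm2p_\pm x$. By (5.4) and (5.5), a nonzero submodule of $T_\pm$ contains $p_\pm(M\otimes V)=T_\pm$. So each $T_\pm$ is zero or simple. They are not isomorphic, because the graph of an isomorphism would be a submodule that is not $k$-stable.

Suppose $k^2=0$ and let $Y\ne0$ be a submodule. Then $Y'=Y\cap\ker k$ is nonzero. By (5.4) and (5.5), $Y$ contains $k\,\mathrm{End}(V)Y'=\mathrm{im}\,k$. So $\mathrm{im}\,k$ is the simple socle.

It now follows from (5.4) that $xkY\subset Y$ for all $x$. If $kY\ne0$, then (5.5) gives $Y=M\otimes V$. So $\ker k$ is the unique maximal submodule.

(2) By (1) we may regard $T$ as a submodule of $M\otimes V$.

If $k^2=1$, change the sign of $\mathsf K$ if necessary so that $T=T_+$, and put $p=p_+$. By (5.3), the restriction of $\mathsf K^V$ to $T\otimes V$ is $1+uk''+O(u^2)$. So $\mathbf k_{T,V}$ is scalar. Moreover,
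$$(\mathrm{id}\otimes\xi)(k'')=2p\,x_\xi|_T\qquad\text{when }\xi(1)=0.$$

If $k^2=0$, put $p=k$. The restriction is now $uk''+O(u^2)$, with
$$(\mathrm{id}\otimes\xi)(k'')=p\,x_\xi|_T\qquad\text{when }\xi(1)=0.$$
These operators are not all zero, by (5.2), (5.5) and $p|_T=0$. So $k''$ is not scalar, and the restriction is $u\mathsf K_{T,V}$. The remark after (5.1) gives $\mathfrak d(T,V)=\mathfrak d(M,V)-2$.

(3) By (2), the module $T$ determines which of the two cases occurs. Define $\Phi:\mathrm{End}V\to\mathrm{End}T$ by $\Phi(x)=p\,x|_T$. Then $\Phi(1)$ is $1$ in the first case and $0$ in the second. The formulas in (2) express each $\Phi(x_\xi)$ through $\mathsf K_{T,V}$. Hence $T$ determines $\Phi$ up to a nonzero scalar.

The matrix entries of $\Phi$ are those of the $B$-linear composite
$$T\otimes D^{-1}V\to M\to T\otimes DV,$$
whose two factors are adjoint to the inclusion of $T$ and to $p$. The image of this composite is isomorphic to $M$.

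(4) Put $\kappa=\mathbf k_{M,V'}$ and $\mathbf r=\mathbf r_{V,V'}$. The map $\mathbf r$ is invertible by (C2). By (5.1),
$$\mathsf K_{M,V'}^V(1)=(1\otimes\mathbf r^{-1})(\kappa\otimes1)(1\otimes\mathbf r).$$
We claim that $(g\otimes1)(1\otimes\mathbf r)$ is nonzero on $T\otimes V'$ for every nonzero $g\in\mathrm{End}_B(M\otimes V')$. Its adjoint is the composite
$$T\otimes V'\otimes D^{-1}V\to T\otimes D^{-1}V\otimes V'\to M\otimes V'\xrightarrow{\ g\ }M\otimes V'.$$
The first map comes from $\mathbf r$ by duality. It is invertible because $V'\otimes D^{-1}V$ is simple by (C2). The second map is onto. This proves the claim.

Apply the claim to $g=\kappa-a$ for $a\in\mathbb F$. It shows that the restriction of $\mathsf K_{M,V'}^V$ to $T$ is primitive, and that its value at $z=1$ is scalar exactly when $\kappa$ is. The remark after (5.1) gives $\mathfrak d(T,V')=\mathfrak d(M,V')$. Now use (1). ∎

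Parts (1) and (2) show that $\ell_V(M)\in\mathbb Z_{\ge0}\cup\{\infty\}$. Together with (3) they give the following count.

**Corollary 5.2.** *Start from $M$, and $n$ times in succession tensor with $V\in\mathcal F_0$ and take a simple quotient. The number of possible results is one if $n\le\ell_V(M)$, and two otherwise.*

**Proof of Theorem D.** Suppose the product is simple. Then $V_1\otimes\dots\otimes V_n$ is simple, so its factors can be permuted. Hence each $M\otimes V_k\otimes V_l$ with $k\ne l$ is simple, and so are $M\otimes V_k$ and $V_k\otimes V_l$. Since $M\otimes V_k\cong M\otimes\overline{V_k}$, the module $\overline{V_k}\otimes V_l$ is simple too.

For the converse, put $M'=M\otimes V_1$. By induction on $n$, it suffices to show that $M'\otimes V_l$ is simple for $l\ge2$.

Lemma 4.1 gives $\mathfrak d(M',V_l)=0$, so $M'\otimes V_l\cong M'\otimes\overline{V_l}$. If $V_l$ or $\overline{V_l}$ is admissible, Theorem 4.3(2) applies. Otherwise $V_l\in\mathcal F_0$. Then $\mathbf k_{M,V_l}$ is scalar by Proposition 5.1(1). By (5.1) so is $\mathbf k_{M',V_l}$, and hence $M'\otimes V_l$ is simple. ∎

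## 6. Standard modules

For $V\in\mathcal P$ and simple $M$ put
$$\varepsilon_V(M)=\mathfrak d(M,DV)=\mathfrak d(M,V^\dagger).$$
Since $DV$ is admissible, $\varepsilon_V(M)=0$ exactly when $M\otimes DV$ is simple. By Theorem A, the set
$$\mathrm{supp}\,M=\{V\in\mathcal P:\varepsilon_V(M)>0\}$$
is finite. The module $M$ is tempered when $\mathrm{supp}\,M\subset\mathcal F_0$, and discrete when $\mathrm{supp}\,M$ is empty.

Let $\mathcal M_{\le V}$ be the class of simple modules whose support has no element greater than $V$.

**Lemma 6.1.** *Let $V\in\mathcal P$ and $M\in\mathcal M_{\le V}$.*

1. *Every composition factor of $M\otimes V$ lies in $\mathcal M_{\le V}$.*
2. *Every simple quotient $N$ of $M\otimes V$ satisfies $\varepsilon_V(N)>\varepsilon_V(M)$.*
3. *If $V\in\mathcal F_+$, then $\varepsilon_V(f_VM)=\varepsilon_V(M)+1$, and every composition factor $S$ of the radical of $M\otimes V$ satisfies $\varepsilon_V(S)\le\varepsilon_V(M)$.*

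*Proof.* (1) Apply Lemma 4.1 with $A=DW$ for $W>V$, and use (2.4).

(2) By adjunction, $M\subset N\otimes DV$. If equality held, then $M\otimes D^2V=N\otimes DV\otimes D^2V$ would be reducible. This is impossible, because $DV>V$ and so $\varepsilon_{DV}(M)=0$. Thus $M$ is a proper submodule, and $M\subset\ker\mathbf k_{N,DV}$ by Theorem 4.3.

Now apply Lemma 4.1 to $N$ with $W=A=DV$. Both R-matrix terms vanish, and $\mathbf r_{DV,DV}$ is scalar. So the map (4.1) kills $M\otimes DV$. The strict inequality gives $\varepsilon_V(M)<\varepsilon_V(N)$.

(3) Apply Lemma 4.1 with $W=V$ and $A=V^\dagger$. By (C4), every composition factor $S$ of $M\otimes V$ has $\varepsilon_V(S)\le\varepsilon_V(M)+1$. For the head this is an equality by (2). For factors of the radical it is strict, because the map (4.2) kills $\mathrm{rad}(M\otimes V)\otimes V^\dagger$. ∎

**Proposition 6.2.** *Let $m=\{V_1\le\dots\le V_n\}$ be a nonempty multiset in $\mathcal F_+$. Let $N$ be simple, with $\varepsilon_W(N)=0$ for all $W\ge V_1$. Put*
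$$\Pi=N\otimes V_1\otimes\dots\otimes V_n,\qquad J=f_{V_n}\cdots f_{V_1}N .$$

1. *$\Pi$ and $N\otimes L(m)$ have simple head $J$. Moreover $[\Pi:J]=1$ and $\max\mathrm{supp}\,J=V_n$.*
2. *$J$ is the image of $\mathbf k_{N,L(m)}$.*
3. *If all $N\otimes V_k$ and all $\overline{V_k}\otimes V_l$ with $k\ne l$ are simple, then $N\otimes L(m)\cong J$.*

*Proof.* (1) We use induction on $n$. Let $V=V_n$ occur $r$ times in $m$, and write $\Pi=X\otimes V^{\otimes r}$. By induction, or trivially if $X=N$, the module $X$ has a simple head of multiplicity one.

Put $A=(V^{\otimes r})^\dagger$, so that $\overline A\cong(DV)^{\otimes r}$. By Theorem D and (2.4), $N\otimes\overline A$ is simple. Hence $\mathbf k_{N,A}$ is invertible. For $V_k<V$, both $V_k\otimes A$ and $V_k\otimes\overline A$ are simple by (2.4) and (C2).

Iterating (4.1) therefore gives a K-matrix for $(X,A)$ which is invertible at $z=1$. Lemma 4.2, applied to the admissible module $V^{\otimes r}$, shows that $\Pi$ has simple head. Both $J$ and $N\otimes L(m)$ are quotients of $\Pi$, which proves the first assertion. Lemma 6.1 gives $\max\mathrm{supp}\,J=V$.

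Let $S$ be a composition factor of $X$. By Lemma 6.1(1), $\varepsilon_W(S)=0$ for all $W\ge V$. Applying Lemma 6.1 $r$ times gives:
$$\begin{aligned}&\text{the composition factors of }S\otimes V^{\otimes r}\text{ all lie in }\mathcal M_{\le V};\\ &\text{one of them is }f_V^rS,\text{ with }\varepsilon_V=r,\text{ and all the others have }\varepsilon_V<r.\end{aligned}\tag{6.1}$$
Since $f_V$ is injective, $[\Pi:J]=[X:\mathrm{hd}X]=1$.

(2) Put $Y=N\otimes\overline{V_1}\otimes\dots\otimes\overline{V_n}$. It has the same composition factors as $\Pi$. It contains $J$ as a submodule, by Theorem 4.3(1).

Any submodule $Y'\subset Y$ with simple head $J$ equals this copy of $J$. Indeed, $[Y:J]=1$ forces $Y'$ to contain that copy, and prevents the copy from lying in the radical of $Y'$.

By (C1), $N\otimes\overline{L(m)}$ embeds in $Y$. So we may take $Y'=\mathrm{im}\,\mathbf k_{N,L(m)}$.

(3) The hypotheses give $N\otimes V_k\cong N\otimes\overline{V_k}$ and $\overline{V_k}\otimes V_l\cong V_l\otimes\overline{V_k}$. In $N\otimes V_n\otimes\dots\otimes V_1$, reflect $V_n$ and move it to the right end, then treat $V_{n-1}$ in the same way, and so on. This gives $N\otimes V_n\otimes\dots\otimes V_1\cong Y$. By (C1), we may take $Y'=N\otimes L(m)$ in the argument for (2). ∎

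## 7. The classification

The main step is the following converse to Lemma 6.1.

**Proposition 7.1.** *Let $N$ be simple and not discrete, and put $V=\max\mathrm{supp}\,N$. Then every simple submodule $M$ of $N\otimes DV$ lies in $\mathcal M_{\le V}$.*

*Proof.* Suppose not, and put $W=\max\mathrm{supp}\,M$, so that $W>V$. Consider the map (4.1) on $N\otimes DV\otimes DW$:
$$(1\otimes\mathbf r_{\overline{DW},DV})(\mathbf k_{N,DW}\otimes1)(1\otimes\mathbf r_{DV,DW}).$$
Its two left factors are invertible, by (2.4) and because $\varepsilon_W(N)=0$. So its kernel is $N\otimes Q$, where $Q=\ker\mathbf r_{DV,DW}$.

Its restriction to $M\otimes DW$ is a scalar multiple of $\mathbf k_{M,DW}$. This is not injective, because $\varepsilon_W(M)>0$. So we can choose a simple submodule
$$S\subset(M\otimes DW)\cap(N\otimes Q).$$
In particular $Q\neq0$. By (C2), $e(V)<e(W)\le e(V)+h$, and hence $W\in\mathcal F_+$. The inclusion $S\subset M\otimes DW$ gives
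$$M\cong f_WS.\tag{7.1}$$

*Case 1: $W=DV$.* By (2.2), $Q=\mathrm{coev}(\mathbf 1)$. Hence $N\otimes\mathrm{coev}(\mathbf 1)=S\subset M\otimes D^2V$, and so $N\otimes DV\subset M$. Then $N\otimes DV$ is simple, which contradicts $V\in\mathrm{supp}\,N$.

*Case 2: $W\ne DV$.* The submodule $Q$ is proper, so by (C1) it does not have $L(\{DV,DW\})$ as a composition factor. By (C3), each composition factor of $Q$ is some $L(m)$, where $m$ is nonempty and every member $A$ of $m$ satisfies
$$e(A)>e(V)+h\ge e(W).\tag{7.2}$$
For such $A$ we have $D^{-1}A\in\mathcal F_+$ and $D^{-1}A>V$, so $N\otimes A$ is simple. By (2.4), Proposition 6.2(3) applies, and $N\otimes L(m)$ is simple.

It follows that $S\cong N\otimes L(m)$ for one of these $m$. By Proposition 6.2(1) and (7.2),
$$\max\mathrm{supp}\,S=\max m>W.\tag{7.3}$$

Let $L(m')$ be a simple quotient of $L(m)\otimes W$. By (C3) and (7.2), every member of $m'$ lies in $\mathcal F_+$ and is at least $W$. The module $N\otimes L(m')$ is a quotient of $S\otimes W$, so by (7.1) its head is $M$. The multiset $m'$ is nonempty, since $M\not\cong N$.

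Proposition 6.2(1) now gives $\max m'=\max\mathrm{supp}\,M=W$. So $m'$ consists of $r\ge1$ copies of $W$, and $M\cong f_W^rN$. By (7.1) and the injectivity of $f_W$, we get $S\cong f_W^{r-1}N$. This module lies in $\mathcal M_{\le W}$ by Lemma 6.1(1), which contradicts (7.3). ∎

For a finite nonempty set $\Omega\subset\mathcal P$, let $\Sigma(\Omega)$ be the set of $W\in\mathcal P$ such that

* $e(W)\le\max e(\Omega)$, and
* the spectral parameter of $W$ differs from that of some member of $\Omega$ by a factor in $q^{\mathbb Z}$.

This set is finite, since $e\ge0$ on $\mathcal P$. Put $\Sigma(\emptyset)=\emptyset$.

**Proof of Theorem C.**

*Existence.* Let $N$ be simple and not discrete. Put $\Sigma=\Sigma(\mathrm{supp}\,N)$ and $V=\max\mathrm{supp}\,N$. Choose a simple submodule $M\subset N\otimes DV$, so that $N$ is a quotient of $M\otimes V$.

By Proposition 7.1, $M\in\mathcal M_{\le V}$. By Lemma 6.1(2), $\varepsilon_V(M)<\varepsilon_V(N)$. Lemma 4.1 and (2.4) give
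$$\varepsilon_W(M)\le\varepsilon_W(N)+\mathfrak d(DV,DW)\qquad(W\in\mathcal P),$$
so $\mathrm{supp}\,M\subset\Sigma$ by (C2).

Repeat this step with $M$ in place of $N$. At each step the pair $(V,\varepsilon_V)\in\Sigma\times\mathbb Z_{>0}$ decreases lexicographically. So we reach a discrete module after finitely many steps. Read backwards, the steps form a chain ending at $N$, with all $V_k\in\Sigma$.

*Uniqueness.* In any chain, Lemma 6.1 gives $V_k=\max\mathrm{supp}\,M_k$ for $k\ge1$. So $n=0$ exactly when $N$ is discrete, and otherwise $N$ determines $V_n$. Then $N$ determines $M_{n-1}$, by Theorem 4.3(3) or Proposition 5.1(3). Induction gives uniqueness. The formula for $V_n$ also shows that $N$ is tempered exactly when all $V_k$ lie in $\mathcal F_0$.

*The count.* By uniqueness it suffices to count chains. A step with $V\in\mathcal F_+$ has exactly one outcome. The $m(V)$ steps with a given $V\in\mathcal F_0$ start from a module $M'$ with $\ell_V(M')=\ell_V(M)$, by Proposition 5.1(4). By Corollary 5.2 they have two outcomes if $m(V)>\ell_V(M)$, and one otherwise. ∎

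**Proof of Theorem B.** Part (1) is Proposition 6.2 with $N=T$.

For (2), note that $J(T,m)=f_{V_n}\cdots f_{V_1}T$. So its chain is the chain of $T$ followed by the steps $V_1,\dots,V_n$. Conversely, every chain splits uniquely into an initial part in $\mathcal F_0$, which ends at a tempered module, and a final part in $\mathcal F_+$. Thus (2) follows from Theorem C.

For (3), order multisets in $\mathcal F_+$ lexicographically, by comparing multiplicities from the largest element downwards. We claim that every composition factor $J(T',m')$ of $T\otimes V_1\otimes\dots\otimes V_n$ other than the head has $m'<m$.

Write this module as $X\otimes V^{\otimes r}$, as in the proof of Proposition 6.2, and use (6.1). For a factor in $\mathcal M_{\le V}$, the multiset $m'$ contains nothing larger than $V$. By Lemma 6.1(3) it contains $V$ exactly $\varepsilon_V$ times. This settles the factors with $\varepsilon_V<r$. The remaining factors are the $f_V^rS$ with $S$ a composition factor of $X$, and for these the claim follows by induction.

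Put $\Sigma=\Sigma(m\cup\mathcal F_0)$. By Lemma 4.1, (2.4) and (C2), all these composition factors have support in $\Sigma$. By the existence part of the proof of Theorem C, all members of $m'$ lie in $\Sigma$. The lexicographic order on multisets in a finite set is a well-order.

Hence the classes $[T][V_1]\cdots[V_n]$ are related to the classes of simple modules by an invertible unitriangular matrix. They therefore form a basis of $K_0(\mathcal M)$. ∎

**Remark 7.2.** A discrete module $N$ is never of the form $M\otimes L(m)$ with $m\ne\emptyset$. If it were, then also $N\cong M\otimes\overline{L(m)}$. After replacing $m$ by its reflection if necessary, some member $V$ of $m$ of maximal exponent lies in $\mathcal P$. By (C1) and adjunction, the ordered product of the other members maps nontrivially to $L(m)\otimes DV$. This map is not onto, by comparison of highest weights. So $N\otimes DV$ is reducible, a contradiction.

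In particular, among the modules $\chi\otimes L(m)$ with $\chi$ one-dimensional, such as those in the rank one classification of [IT], only the characters $\chi$ themselves can be discrete.

## References

[AK] T. Akasaka, M. Kashiwara, *Finite-dimensional representations of quantum affine algebras*, Publ. RIMS 33 (1997).

[ALPV] A. Appel, J.-R. Li, T. Przeździecki, B. Vlaar, *Quantum loop symmetric pairs and meromorphic abelian K-matrices*, arXiv:2611.17138.

[AV1] A. Appel, B. Vlaar, *Trigonometric K-matrices for finite-dimensional representations of quantum affine algebras*, arXiv:2203.16503.

[AV2] A. Appel, B. Vlaar, *Tensor K-matrices for quantum symmetric pairs*, Comm. Math. Phys. (2025), arXiv:2402.16676.

[C] V. Chari, *Braid group actions and tensor products*, Int. Math. Res. Not. (2002).

[FM] E. Frenkel, E. Mukhin, *Combinatorics of q-characters of finite-dimensional representations of quantum affine algebras*, Comm. Math. Phys. 216 (2001).

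[FO] R. Fujita, S.-j. Oh, *Q-data and representation theory of untwisted quantum affine algebras*, Comm. Math. Phys. 384 (2021).

[FR] E. Frenkel, N. Reshetikhin, *The q-characters of representations of quantum affine algebras and deformations of W-algebras*, Contemp. Math. 248 (1999).

[GM] L. Gow, A. Molev, *Representations of twisted q-Yangians*, Selecta Math. 16 (2010).

[GRW] N. Guay, V. Regelskis, C. Wendlandt, *Representations of twisted Yangians of types B, C, D: I*, Selecta Math. 23 (2017); *II*, arXiv:1708.00968.

[IT] T. Ito, P. Terwilliger, *The augmented tridiagonal algebra*, Kyushu J. Math. 64 (2010).

[Ka] M. Kashiwara, *On level-zero representations of quantized affine algebras*, Duke Math. J. 112 (2002).

[KKKO] S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, *Simplicity of heads and socles of tensor products*, Compos. Math. 151 (2015).

[KKOP] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *PBW theory for quantum affine algebras*, J. Eur. Math. Soc. 26 (2024), arXiv:2011.14253.

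[Ko] S. Kolb, *Quantum symmetric Kac–Moody pairs*, Adv. Math. 267 (2014).

[KP] M. Kashiwara, E. Park, *Categorical crystals for quantum affine algebras*, J. Reine Angew. Math. 792 (2022).

[KS] D. Kazhdan, Y. Soibelman, *Representations of quantum affine algebras*, Selecta Math. 1 (1995).

[Mo] A. Molev, *Finite-dimensional irreducible representations of twisted Yangians*, J. Math. Phys. 39 (1998).

[MR] A. Molev, E. Ragoucy, *Representations of reflection algebras*, Rev. Math. Phys. 14 (2002).

[Mu] A. Mudrov, *Irreducibility of fusion modules over twisted Yangians at generic point*, arXiv:math/0612738.

[S] P. Schlösser, *Characters of quantum symmetric pairs*, arXiv:2608.25613.
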